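\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate[1]{label=(\alph*)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
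\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Lalg}{L^{\mathrm{alg}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\ev}{ev}

\title[Non-vanishing of the syntomic elliptic polylogarithm]{The non-vanishing of the syntomic elliptic polylogarithm for most primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The syntomic regulators and the non-critical $p$-adic $L$-values in the $p$-adic Beilinson conjecture are expected to be non-zero. We prove results of this kind for the elliptic polylogarithm, with the class fixed and the prime varying. For every elliptic curve over a number field and in every weight, the Eisenstein class at a point of order $N$ has non-zero syntomic regulator at all ordinary primes outside a set of upper density at most $N^{-1+o(1)}$. For every imaginary quadratic field and every infinity type $(l,k)$ with $k,l\geq0$, we show that for $100\%$ of the Hecke characters the non-critical value of Katz' $p$-adic $L$-function is non-zero for a proportion $1-o(1)$ of the primes.
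\end{abstract}

\maketitle

\section{Introduction}
A regulator formula is informative only if its two sides are non-zero. In Beilinson's conjectures this usually costs nothing, because the $L$-value is, up to the functional equation, a convergent Euler product. Perrin-Riou's $p$-adic Beilinson conjecture \cite{PR} compares a syntomic regulator with the value of a $p$-adic $L$-function outside its range of interpolation. Both sides are again expected to be non-zero, but now there is no Euler product to appeal to.

The elliptic polylogarithm of Beilinson and Levin \cite{BL} illustrates the situation. Its syntomic realization was computed by Bannai--Kobayashi--Tsuji for CM curves \cite{BKT}, by Bannai--Kings along torsion sections over the ordinary locus \cite{BKi1}, and by Sprang on the universal ordinary elliptic curve \cite{Sp2}. The coordinates of the resulting Eisenstein classes are the negative moments
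\begin{equation}\label{eq_moment}
\int_{\Zp^\times\times\Zp}x^{-l-1}y^k\,\dd\mu_P(x,y),\qquad k,l\geq0,
\end{equation}
of Katz' two-variable Eisenstein measure. At CM points, character sums of these moments are non-critical values of Katz' $p$-adic $L$-function. For the corresponding cases of the $p$-adic Beilinson formula see \cite{CdS}, \cite{BKi2} and \cite{SV}. None of these formulas says whether the numbers in it vanish.

Two kinds of non-vanishing results are available beyond the case of $p$-adic logarithms of units, where the Baker--Brumer theorem applies. One may fix $p$ and vary the character. For instance, Lamplugh \cite{Lam} and Tanaka \cite{Tan} show that all but finitely many twists in a split prime tower have a unit $L$-value. The exceptional set depends on $p$, so nothing follows for a single character as $p$ grows. Or one may fix the class and vary $p$. Here Bachmann \cite{Bac} has recently proved that there are infinitely many non-Wolstenholme and non-Wieferich primes. The first statement implies $\zeta_p(3)\neq0$ for infinitely many $p$. Positive densities and a further example are obtained in \cite{W1,W2,W3}. These results concern a few Artin--Tate motives of small weight. We know of no result in the literature showing that a higher $K$-theory class on an elliptic curve has non-zero syntomic regulator in $\Sym^kH^1$, $k\geq1$, at infinitely many primes.

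In this paper we prove such statements for all elliptic curves and in all weights, with densities close to one. For a torsion point $P\neq0$ of an elliptic curve $E$ over a number field $F$, let $\Eis^k(P)\in H^{k+1}_{\mathrm{mot}}(E^k_{F(P)},\QQ(k+1))$ be the Eisenstein class.

\begin{introthm}[cf.\ Theorem \ref{thm_Eis}]\label{thmA}
For every $E/F$ and $k\geq1$ there is a constant $C$ with the following property. If $P$ has order $N\geq3$, then the syntomic regulator of $\Eis^k(P)$ is non-zero above every ordinary prime of $F$ outside a set of upper density at most $C\log N/[F(P):F]$.
\end{introthm}

The bound is at most $N^{-1+o(1)}$, and it is $O(N^{-2}\log N)$ if $E$ has no complex multiplication.

Now let $K$ be an imaginary quadratic field and $k,l\geq0$. A Hecke character $\chi$ of $K$ has type $(l,k)$ if $\chi((\beta))=\beta^l\bar\beta^k$ for $\beta$ congruent to $1$ modulo the conductor. Then $s=0$ is not critical for $L(\chi,s)$. For an embedding $\iota\colon\Qbar\to\Qbar_p$ inducing a split prime $\fp$ of $K$, let $L_\iota(\chi)$ be the value of Katz' $p$-adic $L$-function which corresponds to $L(\chi,0)$. It is normalized in \S\ref{subsec_Katz}.

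\begin{introthm}[cf.\ \S\ref{subsec_B}]\label{thmB}
Fix $K$ and $(l,k)$. As $Y\to\infty$, a proportion $1-o(1)$ of the Hecke characters $\chi$ of type $(l,k)$ with conductor of norm at most $Y$ have the following property. For every prime $\fp$ of $K$ outside a set of upper density at most $\exp(-(\log Y)^{1/6})$, the value $L_\iota(\chi)$ is a unit for some $\iota$ inducing $\fp$.
\end{introthm}

In a split prime tower we can treat all but finitely many characters, and all embeddings.

\begin{introthm}[cf.\ \S\ref{subsec_C}]\label{thmC}
Let $\chi_0$ be a Hecke character of type $(l,k)$, let $\fl$ be a split prime of $K$, and let $\mathcal N$ be the set of ray class characters of $\fl$-power conductor. For every $\varepsilon>0$ there is a finite set $\mathcal N_\varepsilon\subset\mathcal N$ with the following property. For every finite set $\mathcal N'\subset\mathcal N\setminus\mathcal N_\varepsilon$, the primes $\fp$ such that $L_\iota(\chi_0\nu)$ is a unit for all $\nu\in\mathcal N'$ and all $\iota$ inducing $\fp$ have lower density at least $1-\varepsilon$.
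\end{introthm}

So in each layer of the tower, and for a proportion $1-\varepsilon$ of the primes, the number of vanishing $p$-adic $L$-values is bounded independently of the layer and of $p$.

These theorems fall short of the expected non-vanishing at every prime. We obtain density close to one rather than one, we do not treat supersingular primes, and the bounds say nothing about points of small order or characters of small conductor.

The proof runs as follows. By the Kummer congruences, \eqref{eq_moment} is congruent to an Eisenstein--Kronecker number of index close to $p$. This is an elliptic counterpart of the finite polylogarithm, cf.\ \cite{Bes}. The elliptic polylogarithm satisfies a differential system which does not depend on $p$. Modulo $p$ this system acquires a first integral with poles of order $O(p)$, and the value of this integral on the solution through $P$ is the moment. If the moments vanish at many torsion points, a fixed interpolation matrix therefore loses a fixed proportion of its rank modulo $p$. The matrix has full rank and small height in characteristic zero, so this can happen only for few $p$.

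Comparing the size of one determinant with its corank modulo many primes is also the principle of \cite{Bac}. There it hinges on a numerical inequality. Here the gain is proportional to the number of torsion points while the cost is logarithmic, which is why the curve and the weight can be arbitrary. Our zero estimate is a form of Shidlovskii's lemma at several points, cf.\ \cite{BB}. To reach Hecke characters we shorten character sums by Galois conjugation, as in \cite{Sin} and \cite{Lam}, and then apply Minkowski's theorem. The non-degeneracy needed in this step comes from the complex derivative $L'(\chi,0)\neq0$.

\section{Eisenstein--Kronecker numbers modulo $p$}\label{sec_EK}
In this section we fix notation and describe the moments \eqref{eq_moment} modulo $p$.

\subsection{Conventions}
We view $\Qbar$ inside $\CC$. An \emph{embedding} is a homomorphism $\iota\colon\Qbar\to\Qbar_p$ for some prime $p$. Congruences are taken modulo the maximal ideal of $\overline{\ZZ}_p$ unless stated otherwise. We say that $p$ is \emph{large} if it lies outside a finite set depending on the data under discussion. In particular, for large $p$ our curve has good reduction, our number fields are unramified at $p$, the orders of our torsion points are prime to $p$, and any finitely many given non-zero algebraic numbers are units above $p$.

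Let $\mathcal D$ be a set of embeddings. We write $\delta_p$ for the Haar measure of the set of $g\in\Gal(\Qbar/\QQ)$ with $\iota_p\circ g\in\mathcal D$, where $\iota_p$ is any embedding into $\Qbar_p$. The \emph{upper density} of $\mathcal D$ is
\[
\limsup_{Y\to\infty}\frac1Y\sum_{p\leq Y}\delta_p\log p.
\]
Suppose that $\mathcal D$ contains all embeddings above a set of primes of a number field $F$. Then that set, ordered by norm, has upper density at most $[F:\QQ]$ times the upper density of $\mathcal D$.

\subsection{The Kronecker theta function}
Let $E/F$ be given by $\wp'^2=4\wp^3-g_2\wp-g_3$ with $g_2,g_3\in4\Ocal_F$. Write $\omega=\dd\wp/\wp'=\dd z$ and $\partial=\dd/\dd z$. Let $\Lambda$ be the period lattice and let $\sigma,\zeta$ be its Weierstra\ss{} functions. Let $\eta\colon\CC\to\CC$ be the $\mathbb R$-linear map with $\zeta(z+\gamma)=\zeta(z)+\eta(\gamma)$ for $\gamma\in\Lambda$. We choose a lift $z_P\in\CC$ of each torsion point $P$ and put $e_1(P)=\zeta(z_P)-\eta(z_P)$ for $P\neq0$.

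\begin{lem}\label{lem_torsion}
For $0\neq P\in E[N]$ the numbers $N^2\wp(P)$, $N^3\wp'(P)/2$ and $N^2e_1(P)$ are algebraic integers. All conjugates of $e_1(P)$ are $O_E(N)$.
\end{lem}
\begin{proof}
The assertions on $\wp$ and $\wp'$ follow from the division polynomials. If $P$ has exact order $N'$, then
\[
N'e_1(P)=\sum_{j=1}^{N'-2}\bigl(e_1(P)+e_1(jP)-e_1((j+1)P)\bigr).
\]
The square of the $j$-th term is $\wp(P)+\wp(jP)+\wp((j+1)P)$, and all conjugates of this sum are $O_E(N^2)$.
\end{proof}

As in \cite{BKT}, define elliptic functions $L_n$ by
\[
\frac{\sigma(z+w)}{\sigma(z)\sigma(w)}e^{-\zeta(z)w}=\sum_{n\geq0}L_n(z)w^{n-1}.
\]
Then $L_n\in\QQ[g_2,g_3,\wp,\wp']$ has a pole of order at most $n$ at $0$. With an indeterminate $X$, define $\Theta_k\in F(E)[X]$ by
\[
e^{Xw}\sum_{n\geq0}L_nw^{n-1}=\frac1w+\sum_{k\geq0}\Theta_k\frac{w^k}{k!}.
\]
The polynomial $\Theta_k$ has degree $k+1$ and satisfies
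\begin{equation}\label{eq_shift}
\Theta_k(X+X')=\sum_{i=0}^k\binom ki X'^{\,i}\Theta_{k-i}(X)+\frac{X'^{\,k+1}}{k+1}.
\end{equation}
For a scalar $s$, let $\partial_s$ be the derivation extending $\partial$ with $\partial_sX=-\wp-s$. For a torsion point $P\neq0$ let
\[
e_{k,r}(P;s):=(\partial_s^r\Theta_k)(P)\big|_{X=e_1(P)}.
\]
This is the algebraic Eisenstein--Kronecker series of weight $k+r+1$, evaluated on the splitting of the Hodge filtration spanned by $(\wp+s)\omega$. The Hodge decomposition corresponds to $s=e_2^*(\Lambda)$. For this value, \cite[Theorem 1.17]{BKo} gives
\begin{equation}\label{eq_series}
e_{k,r}(P;e_2^*)=\frac{(-1)^{k+r}r!}{A(\Lambda)^k}\sum_{\gamma\in z_P+\Lambda}\frac{\bar\gamma^k}{\gamma^{r+1}}\qquad(r>k+1),
\end{equation}
where $\pi A(\Lambda)$ is the area of $\CC/\Lambda$.

\subsection{Katz' measure}
Call $\iota$ \emph{ordinary} if $E$ has good ordinary reduction at $\iota$. Let $\iota$ be ordinary and $p$ large. The unit root line is spanned by $(\wp+s_\iota)\omega$ for a unique $p$-adic integer $s_\iota$. If $E$ has complex multiplication, then $s_\iota=\iota(e_2^*)$, since both lines are the eigenline of the endomorphisms complementary to $\omega$. Let $a\in\Fbar^\times$ be the Hasse invariant, so that $\partial^p=a\partial$ on $\Fbar(E)$.

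\begin{lem}\label{lem_Hasse}
For $s=s_\iota$ we have $\partial_s^p=a\partial_s$ on $\Fbar(E)[X]$.
\end{lem}
\begin{proof}
The unit root line reduces to the kernel of the Cartier operator, so $\wp+s=\partial h$ for some $h\in\Fbar(E)$. The derivation $\partial_s^p-a\partial_s$ kills $\Fbar(E)$ and maps $X$ to $-(\partial^p-a\partial)h=0$.
\end{proof}

Choose a trivialization of the formal group and write its canonical differential as $\Omega_p^{-1}\omega$. Then $\Omega_p$ is a unit and $a\Omega_p^{p-1}\equiv1$. The numbers $\Ecal_{k,r}=\Omega_p^{k+r+1}e_{k,r}(P;s_\iota)$ are the values of the $p$-adic Eisenstein--Kronecker series. Let $\phi$ be the Frobenius lift given by the canonical subgroup. The restriction $\mu_P$ of Katz' measure to $\Zp^\times\times\Zp$ is an integral measure with
\[
\int x^ry^k\,\dd\mu_P=(1-p^r\phi^*)\Ecal_{k,r}\qquad(k,r\geq0),
\]
see \cite{Kat}, \cite[\S5]{BKi1} and \cite[Part II]{Sp1}. In \cite{Sp1,Sp2} everything is smoothed by an auxiliary integer. If that integer is $1$ modulo the order of $P$, the smoothing only multiplies each moment and each class by an elementary factor.

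\begin{defin}
Fix $k,l\geq0$. We define elements of $\Fbar$ by
\[
m_\iota(P):=e_{k,p-2-l}(P;s_\iota),\qquad c_\iota(P):=e_{k+1,0}(P;s_\iota)-a^{-1}e_{k+1,p-1}(P;s_\iota).
\]
\end{defin}

Since $x^{p-1}\equiv1$ on $\Zp^\times$, we obtain
\begin{equation}\label{eq_Kummer}
\int x^{-l-1}y^k\,\dd\mu_P\equiv\Omega_p^{p-1+k-l}m_\iota(P),\qquad \phi^*\Ecal_{k+1,0}\equiv\Omega_p^{k+2}c_\iota(P).
\end{equation}

\section{The polylogarithmic differential system}\label{sec_system}
We now introduce the differential system and its formal solutions at torsion points. Fix $k,l\geq0$, an integer $N\geq2$ and a non-zero divisor
\[
\bb=\sum_{Q\in S}b_Q[Q],\qquad b_Q\in\Qbar,\quad S\subset E[N].
\]
Fix also a non-empty set $Z\subset E[N]\setminus S$. Until Theorem \ref{thm_main} we assume that $0\in S$ and $|S|\leq|Z|$.

For $Q\in E[N]$ put $h_Q(z)=\zeta(z-z_Q)-\zeta(z)+\eta(z_Q)$. Thus $h_0=0$, and otherwise
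\[
h_Q=\frac{\wp'+\wp'(Q)}{2(\wp-\wp(Q))}-e_1(Q).
\]
Define
\[
G_j:=\sum_{Q\in S}b_Q\,\Theta_j(z-Q,X+h_Q)\in\Qbar(E)[X].
\]
The coefficient of $X^i$ in $G_j$ has poles only on $S$, of order at most $j+1-i$. We have $\partial_s(X+h_Q)=-\wp(z-Q)-s$ and $e_1(P)+h_Q(P)=e_1(P-Q)$. Hence
\begin{equation}\label{eq_Gvalue}
(\partial_s^rG_j)(P)\big|_{X=e_1(P)}=\sum_Qb_Q\,e_{j,r}(P-Q;s)\qquad(P\in Z).
\end{equation}

Consider the polynomial ring $\Rcal=\Qbar(E)[U,X,I_0,\dots,I_k]$ with the derivation
\[
\partial U=1,\qquad\partial X=-\wp,\qquad\partial I_i=U^{l+i}G_{k-i}.
\]
Let $t=-2\wp/\wp'$ be the parameter of the formal group and $u=\int_0\omega\in F[[t]]$ its logarithm. For $P\in E[N]$ we expand elliptic functions at the point $P+t$, and we put $X_P=\zeta(z_P+u)-\eta(z_P)\in\Qbar((t))$. For $P\in Z$ we extend this expansion to a homomorphism $\Rcal\to\Qbar((t))$, $f\mapsto f_P$, by
\[
U\mapsto u,\qquad X\mapsto X_P,\qquad I_i\mapsto\int_0u^{l+i}(G_{k-i})_P\,\omega.
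\]
It carries $\partial$ to $\dd/\dd u$. In this way every point of $Z$ gives a solution of the same system.

\begin{lem}\label{lem_indep}
For each $P\in Z$ the map $f\mapsto f_P$ is injective.
\end{lem}
\begin{proof}
The series $u=z-z_P$ and $X_P=\zeta(z)-\eta(z_P)$ extend to meromorphic functions on $\CC$. The generating series of the functions $\Theta_j(z-Q,X_P+h_Q)$ is
\[
e^{-\eta(z_P-z_Q)w}\frac{\sigma(z-z_Q+w)}{\sigma(z-z_Q)\sigma(w)}.
\]
Its poles in $z$ are simple and lie on $z_Q+\Lambda$. The residue at $z_P+u_0$ is $e^{\eta(u_0)w}$. Choose $Q$ with $b_Q\neq0$. Analytic continuation around the pole $z_P+u_0$ translates the vector $((I_i)_P)_i$ by
\[
2\pi\sqrt{-1}\;b_Q\bigl(u_0^{l+i}\eta(u_0)^{k-i}\bigr)_{0\leq i\leq k}.
\]
By Legendre's relation the pairs $(u_0,\eta(u_0))$, with $u_0$ in a coset of $\Lambda$, are Zariski dense in $\CC^2$. So these translations span $\CC^{k+1}$, and the group they generate is Zariski dense in it.

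Suppose $f_P=0$. It follows that every coefficient $g\in\Qbar(E)[U,X]$ of $f$, viewed as a polynomial in the $I_i$, satisfies $g_P=0$. Replacing $z$ by $z+\gamma$ with $\gamma\in\Lambda$ fixes $\Qbar(E)$ and translates $(u,X_P)$ by $(\gamma,\eta(\gamma))$. By density again, $g=0$.
\end{proof}

\section{An interpolation matrix}\label{sec_matrix}
In this section we construct a matrix of full rank and small height. Give $U$ and $X$ the degree $1$, and give the $I_i$ the degree $e:=k+l+2$. For $D\geq0$ let $\Rcal_D$ be the $\Qbar(E)$-span of the monomials of degree at most $D$, and let $J=J(D)$ be their number. The space $\Rcal_D$ is stable under $\partial$.

For $m\geq2$ let $\Vcal\subset\Rcal_D$ be the space of polynomials with coefficients in $H^0(E,\Ocal(mZ))$. It has dimension $n=Jm|Z|$ over $\Qbar$. Put
\[
T=J(m+J)+J^2(k+2)+1
\]
and consider
\[
\ev\colon\Vcal\longrightarrow\bigoplus_{P\in Z}t^{-m}\Qbar[[t]]/t^T\Qbar[[t]],\qquad f\mapsto(f_P)_P.
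\]

\begin{prop}\label{prop_zero}
The map $\ev$ is injective.
\end{prop}
\begin{proof}
Suppose $f\neq0$ and $\ev(f)=0$. The $\Qbar(E)$-span $\mathcal W$ of all derivatives of $f$ has a basis $f,\partial f,\dots,\partial^{r-1}f$ with $r\leq J$. Write these elements in terms of the monomials, and let $\Delta\in\Qbar(E)$ be a non-zero $r\times r$ minor of the resulting matrix. It is regular outside $S\cup Z$. Each differentiation raises the pole order on $S$ by at most $k+2$. So $\Delta$ has order at least $-J^2(k+2)$ at the points of $S$.

Fix $P\in Z$ and expand the coefficients at $P$. Let $M$ be the free $\Qbar[[t]]$-module on the $J$ monomials. As $P\notin S$, it is stable under $\partial$. Its intersection with $\mathcal W\otimes\Qbar((t))$ is a $\partial$-stable direct summand of rank $r$. This summand therefore has a basis $\epsilon_1,\dots,\epsilon_r$ with $\partial\epsilon_j=0$.

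The map $g\mapsto g_P$ extends linearly to $M$ and sends the $\epsilon_j$ to constants. They are not all zero, because $f_P\neq0$ by Lemma \ref{lem_indep}. After a constant change of basis they are $1,0,\dots,0$. Write $\partial^if=\sum_jM_{ij}\epsilon_j$. Every $M_{ij}$ has order at least $-m-i$, and $M_{i1}=(\partial^if)_P$ has order at least $T-i$. So $\det(M_{ij})$ has order at least $T-J(m+J)$. The same holds for $\Delta$, which is a multiple of $\det(M_{ij})$ by a power series.

Thus $\Delta$ has order greater than $J^2(k+2)$ at each point of $Z$. Since $|S|\leq|Z|$, its divisor has positive degree, which is impossible.
\end{proof}

Fix $P_0\in Z$. We use the basis of $H^0(E,\Ocal(mZ))$ which consists of $1$, the functions $h_P-h_{P_0}$ for $P\in Z\setminus\{P_0\}$, and the functions $(\wp^i\wp'^j)(z-P)$ for $P\in Z$, $j\in\{0,1\}$ and $2\leq2i+3j\leq m$. Its polar parts show that it reduces to a basis for all large $p$, independently of $m$. Together with the monomials and the powers of $t$, this turns $\ev$ into a matrix.

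\begin{lem}\label{lem_height}
There is a constant $C_1=C_1(E,k,l,D)$ such that the following holds for all sufficiently large $m$. There is a positive integer $d$ such that the entries of $d\cdot\ev$ are algebraic integers whose conjugates are at most $N^{C_1m}$ in absolute value. The prime factors of $d$ are less than $T+m$ or lie in a finite set independent of $m$.
\end{lem}
\begin{proof}
Let $R\in E[N]$. By the addition formula, the coefficient of $t^j$ in $\wp(R+t)$ is an isobaric polynomial of weight $j+2$ over $\ZZ$ in $g_2/4$, $g_3/4$, $\wp(R)$ and $\wp'(R)/2$. The last two are absent if $R=0$. By Lemma \ref{lem_torsion} its denominator divides $N^{j+2}$. The same holds for $\wp'(R+t)$ with $N^{j+3}$. The series $\omega/\dd t$ is integral, and $X_R$ is a primitive of $-\wp(R+t)\omega$ with constant term $e_1(R)$ or $0$. The expansion of $h_P-h_{P_0}$ at $P'$ is $X_{P'-P}-X_{P'-P_0}$.

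An entry of $\ev$ is a coefficient, below $t^T$, of the product of a basis function and a monomial. The expansion of a monomial arises from the above series by a bounded number of multiplications and integrations, and by linear combinations. So we may take
\[
d=d_0\,N^{T+m}\operatorname{lcm}(1,\dots,T+m-1)^{c},
\]
where $c$ depends only on $k,l,D$ and $d_0$ is independent of $m$.

For the archimedean bound we work on any conjugate of $E$. There is $c_0=c_0(E)>0$ such that all our series converge for $0<|t|\leq c_0/N$, and such that $R+t$ has distance $\gg1/N$ from the origin when $|t|=c_0/N$. On this circle $\wp(R+t)\ll N^2$, $\wp'(R+t)\ll N^3$ and $X_R\ll N$. Hence the basis functions are at most $(C'N)^m$ there, with $C'=C'(E)$, and the monomials are bounded independently of $m$. Now use Cauchy's estimate, together with $T=Jm+O(1)$ and $\log\operatorname{lcm}(1,\dots,j)=O(j)$.
\end{proof}

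\section{A first integral modulo $p$}\label{sec_integral}
Let $\iota$ be ordinary and $p$ large. We write $\overline{\Rcal}=\Fbar(E)[U,X,I_0,\dots,I_k]$ for the reduction of $\Rcal$. For $P\in Z$ the expansions of $U$, $X$ and $I_i$ are integral at $\iota$ modulo $t^p$. So $f_P$ is defined modulo $t^p$ for every $f\in\overline{\Rcal}$ whose coefficients are regular at $P$. By Lemma \ref{lem_indep} the only constants of $\partial$ in $\Rcal$ are the scalars. Modulo $p$ there is a further one, and it computes the moments.

\begin{prop}\label{prop_integral}
For every $\lambda\in\Fbar$ there is a non-zero $\varrho\in\overline{\Rcal}$ of degree at most $e$, with coefficients in $H^0(E_{\Fbar},\Ocal(2pS))$, such that
\[
\varrho_P\equiv\sum_Qb_Q\,(m_\iota-\lambda c_\iota)(P-Q)\pmod{t^p}\qquad\text{for all }P\in Z.
\]
\end{prop}
\begin{proof}
Put $s=s_\iota$ and extend $\partial_s$ to $\Fbar(E)[U,X]$ by $\partial_sU=1$. By Lemma \ref{lem_Hasse}, the elements $\Gamma_j=G_j-a^{-1}\partial_s^{p-1}G_j$ are killed by $\partial_s$. Define
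\[
H=\sum_{j=0}^l\frac{(-U)^j}{j!}\,\partial_s^{p-2-l+j}G_k-a\frac{(-U)^{l+1}}{(l+1)!}\Gamma_k-\lambda\Gamma_{k+1}.
\]
The derivative of the sum telescopes, so that
\[
\partial_sH=\frac{(-U)^l}{l!}\bigl(\partial_s^{p-1}G_k+a\Gamma_k\bigr)=a\frac{(-U)^l}{l!}G_k.
\]
The substitution $X\mapsto X-sU$ carries $\partial_s$ to $\partial$. Put
\[
\varrho=H(U,X-sU)-\frac{(-1)^la}{l!}\left(\sum_{i=0}^k\binom ki(-s)^iI_i+\frac{(-s)^{k+1}\deg\bb}{(k+1)e}\,U^e\right).
\]
Then \eqref{eq_shift} gives $\partial\varrho=0$. So $\varrho_P$ is constant modulo $t^p$. Its value at $t=0$ is the asserted one by \eqref{eq_Gvalue}.

The coefficient of $I_0$ shows that $\varrho\neq0$, and the degree of $\varrho$ is at most $e$. Finally, consider the sum of the exponent of $X$ and the pole order of its coefficient at a point of $S$. This sum is at most $j+1$ for each term of $G_j$, and $\partial_s$ raises it by at most one. So all poles have order at most $p+k+1\leq2p$.
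\end{proof}

We can now prove the estimate from which all our results follow.

\begin{thm}\label{thm_main}
Let $k,l\geq0$ and $0<\theta\leq1$. There is a constant $C=C(E,k,l,\theta)$ with the following property. Let $N\geq2$, let $\bb\neq0$ be a divisor with algebraic coefficients supported on $S\subset E[N]$, and let $Z\subset E[N]\setminus S$ be non-empty. Call an ordinary embedding $\iota$ \emph{degenerate} if there is $\lambda\in\Fbar$ such that
\[
\sum_Qb_Q\,(m_\iota-\lambda c_\iota)(P-Q)=0
\]
for at least $\theta|Z|$ points $P\in Z$. Then the degenerate embeddings have upper density at most $C|S|\log N/|Z|$.
\end{thm}
\begin{proof}
We may assume $|S|\leq|Z|$, since otherwise the bound is trivial. Translating $\bb$ and $Z$ together, we may assume $0\in S$. The function $J(D)$ is asymptotic to a constant times a power of $D$. So we can choose $D=D(k,l,\theta)$ with
\[
J':=J(D-e)\geq(1-\theta/4)(J+1).
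\]
Given a large $Y$, let $m=\lceil8|S|Y/(\theta|Z|)\rceil$. By Proposition \ref{prop_zero}, the matrix $d\cdot\ev$ has a non-zero minor $\Delta$ of size $n=Jm|Z|$. It is an integer of a number field $L$ which does not depend on $m$. Its conjugates are at most $n!\,N^{C_1mn}$.

Let $\iota$ be degenerate with $T+m\leq p\leq Y$. Since $m$ is large, so is $p$, and $p\nmid d$. Let $\lambda$ and $Z'\subset Z$ be the scalar and the set of points in the definition, and let $\varrho$ be as in Proposition \ref{prop_integral}. Consider the $\psi\in\overline{\Rcal}$ of degree at most $D-e$ with coefficients in $H^0(E_{\Fbar},\Ocal(mZ-2pS))$. By Riemann--Roch they form a space of dimension at least
\[
J'(m|Z|-2p|S|)\geq(1-\theta/4)^2(J+1)m|Z|.
\]
We impose $\psi_P\equiv0\pmod{t^T}$ for $P\in Z\setminus Z'$. These are at most $(1-\theta)|Z|(T+m)$ linear conditions, and $T+m=(J+1)m+O(1)$. So for large $m$ the solutions form a space of dimension at least $\theta n/2$.

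For each solution, $\psi\varrho$ lies in the reduction of $\Vcal$. It vanishes modulo $t^T$ at $Z\setminus Z'$ because $\psi$ does. It vanishes modulo $t^T$ at $Z'$ because $\varrho_P\equiv0\pmod{t^p}$ there and $p-m\geq T$. Multiplication by $\varrho$ is injective. Hence the reduction of $\ev$ has a kernel of dimension at least $\theta n/2$. As $p$ is unramified in $L$, we get $v_p(\iota\Delta)\geq\theta n/2$.

Let $\delta_p$ be the proportion of degenerate embeddings above $p$. Taking the norm of $\Delta$ to $\QQ$ gives
\[
\frac{\theta n}2\sum_{T+m\leq p\leq Y}\delta_p\log p\leq n\log n+C_1mn\log N.
\]
The primes below $T+m$ contribute $O(Jm)$ to $\sum\delta_p\log p$. Altogether $\sum_{p\leq Y}\delta_p\log p\ll m\log N$ for large $Y$, with a constant depending only on $E,k,l,\theta$. The definition of $m$ gives the result.
\end{proof}

\section{The syntomic regulator of the Eisenstein classes}\label{sec_Eis}
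Let $P\in E(\Qbar)$ have order $N\geq3$. At a prime $w\nmid N$ of $F(P)$ of good reduction, the syntomic regulator of $\Eis^k(P)$ is the class of an extension of filtered $\phi$-modules of the unit object by $\Sym^k\Hcal(1)$, where $\Hcal=H^1(E)(1)$. The moments \eqref{eq_moment} describe this extension over the ordinary locus. In general $E$ is not a canonical lift, so a correction term appears on passing to the fibre. This is the reason for the term $\lambda c_\iota$ above.

\begin{lem}\label{lem_fibre}
Let $k\geq1$ and $l=0$, let $\iota$ be ordinary and $p$ large. There is $\lambda\in\Fbar$ such that $m_\iota(P)=\lambda c_\iota(P)$ for every point $P$ of order $N$ for which the syntomic regulator of $\Eis^k(P)$ vanishes at $\iota$.
\end{lem}
\begin{proof}
Let $W=W(\Fbar)$. Let $W[[v]]$ be the universal deformation ring of the reduction of $E$, with $v=0$ corresponding to $\iota(E)$. Level structures and the trivialization deform uniquely. So $W[[v]]$, its semilinear Frobenius $\phi^*$, the canonical differential $\omega_{\mathrm{can}}$ and the Kodaira--Spencer image $\kappa\in W[[v]]\dd v$ of $\omega_{\mathrm{can}}^2$ do not depend on $P$.

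Divide $\Sym^k\Hcal(1)$ by the multiples of the unit root line. The quotient is generated by the image $\epsilon_0$ of $\omega_{\mathrm{can}}^k$, and $\nabla\epsilon_0=0$, $\Phi\epsilon_0=p^{-1}\epsilon_0$. We use the main theorem of \cite{BKi1}, or equivalently the main theorem of \cite{Sp2} restricted to a torsion section. It implies that the push-out of the Eisenstein extension to this quotient is given by
\[
\nabla\epsilon=c_1\,\Ecal_{k+1,0}\,\epsilon_0\otimes\kappa,\qquad\Phi\epsilon=\epsilon-\rho\,\epsilon_0,\qquad\rho=c_2\int x^{-1}y^k\,\dd\mu_P.
\]
Here $\epsilon$ is the image of the unique lift of $1$ in the step $F^0$ of the Hodge filtration. The constants $c_1,c_2\in\QQ^\times$ depend only on $N$ and $k$.

Suppose that the fibre at $v=0$ splits. Then the horizontal section through $\epsilon(0)$ is fixed by $\Phi$. This section is $\epsilon-h\epsilon_0$ with $h=c_1\int_0\Ecal_{k+1,0}\kappa$. So $h=\rho+p^{-1}\phi^*h$, and $\rho(0)=-p^{-1}(\phi^*h)(0)$.

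Write $h=\sum_{j\geq1}a_jv^j/j$ with $a_j\in W$, and $(\phi^*v)(0)=p\delta$ with $\delta\in W$. Since $p$ is odd, we get
\[
\rho(0)\equiv-\delta\,a_1^p\equiv-c_1\delta\,\frac{\kappa}{\dd v}(0)^p\cdot(\phi^*\Ecal_{k+1,0})(0)\pmod p.
\]
The factor in front of $\phi^*\Ecal_{k+1,0}$ is independent of $P$. Now apply \eqref{eq_Kummer}.
\end{proof}

\begin{thm}\label{thm_Eis}
Let $E$ be an elliptic curve over a number field $F$, let $k,l\geq0$ and $0<\theta\leq1$. There is a constant $C$ such that the following holds for every point $P$ of order $N\geq3$. For all ordinary primes $\fp$ of $F$ outside a set of upper density at most $C\log N/[F(P):F]$, each of the following statements is true for all primes $w\mid\fp$ of $F(P)$, except for some whose local degrees over $F_\fp$ add up to less than $\theta[F(P):F]$.
\begin{enumerate}
\item The moment $\int x^{-l-1}y^k\,\dd\mu_P$ is a unit at $w$.
\item If $k\geq1$, the syntomic regulator of $\Eis^k(P)$ at $w$ is non-zero.
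\end{enumerate}
\end{thm}
\begin{proof}
Take $\bb=[0]$ and let $Z$ be the orbit of $P$ under $\Gal(\Qbar/F)$. Let $\iota$ induce $\fp$, with $p$ large. The points of $Z$ correspond to the embeddings of $F(P)$ extending $\iota|_F$, and $[F(P)_w:F_\fp]$ of them induce $w$. If (a) has too many exceptions at $\fp$, then every $\iota$ above $\fp$ is degenerate with $\lambda=0$, by \eqref{eq_Kummer}. If (b) has too many exceptions, then every such $\iota$ is degenerate for the pair $(k,0)$, by Lemma \ref{lem_fibre}. Theorem \ref{thm_main} gives the bound.
\end{proof}

Theorem \ref{thmA} is the case $\theta=1$ of (b). We have $[F(P):F]\gg N^2$ without complex multiplication \cite{Se1}, and $[F(P):F]\gg\varphi(N)$ in general. The ordinary primes have density one if $E$ has no complex multiplication \cite{Se2}, and also if $F$ contains the field of complex multiplication.

\section{Non-critical values of Katz' $p$-adic $L$-function}\label{sec_Hecke}
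Let $K\subset\CC$ be an imaginary quadratic field with ring of integers $\Ocal$ and discriminant $-d_K$. We fix a curve $E$ as in \S\ref{sec_EK} with period lattice $\Omega\Ocal$, and we identify its torsion points with $K/\Ocal$. We also fix $k,l\geq0$. All embeddings in this section induce split primes. We write $\Cl(\fg)$ for the ray class group modulo $\fg$ and $h(\fg)$ for its order.

\subsection{Reduction modulo $p$}\label{subsec_Katz}
For a Hecke character $\psi$ of type $(-b,k)$ with $b>k$ put
\[
\Lalg(\psi)=(b-1)!\Bigl(\frac{2\pi}{\sqrt{d_K}}\Bigr)^k\,\Omega^{-b-k}L(\psi,0).
\]
We use the same normalization for partial $L$-values. Let $\mathfrak f\neq\Ocal$, and let $\iota$ induce $\fp$, with $p$ large. There is an integral measure on $\Gal(K(\mathfrak fp^\infty)/K)$ whose integral against $\psi^{-1}$, for $\psi$ as above of conductor $\mathfrak f$, is a unit times
\[
\bigl(1-p^{-1}\psi(\fp)^{-1}\bigr)\bigl(1-\psi(\bar\fp)\bigr)\Lalg(\psi).
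\]
For $k=0$ we use instead the measure on $\Gal(K(\mathfrak f\fp^\infty)/K)$, for which the factor at $\bar\fp$ is absent. See \cite{Kat} and \cite[II.4.12, II.4.14]{dS}. For $\chi$ of type $(l,k)$ and conductor $\mathfrak f$, we define $L_\iota(\chi)$ as the integral of $\chi^{-1}$. Only finitely many characters of type $(l,k)$ are unramified, and we disregard them.

The order of $\Ocal^\times$ divides $p-1$, so there is an unramified Hecke character $\tau$ of type $(p-1,0)$. Its reduction at $\iota$ is a character of the class group. After a twist we may assume that $\tau(\fa)\equiv1$ for all $\fa$ prime to $p$.

\begin{lem}\label{lem_Katz}
Let $\chi$ have type $(l,k)$ and let $p$ be large.
\begin{enumerate}
\item $L_\iota(\chi)$ is a unit if and only if $\iota(\Lalg(\chi\tau^{-1}))$ is a unit.
\item For $g\in\Gal(\Qbar/K)$, the value $L_{\iota g}(\chi)$ is a unit if and only if $L_\iota(\chi^g)$ is. In particular, whether $L_\iota(\chi)$ is a unit depends only on the prime induced by $\iota$ on the field of values $K(\chi)$.
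\end{enumerate}
\end{lem}
\begin{proof}
The characters $\chi$ and $\psi=\chi\tau^{-1}$ are congruent, and $\psi$ has type $(-b,k)$ with $b=p-1-l$. The valuations of $p^{-1}\psi(\fp)^{-1}$ and $\psi(\bar\fp)$ are $b-1$ and $k$. So the Euler factors which occur are units, and (a) follows. By the reciprocity law for Eisenstein numbers (\cite[II.3.3]{dS}, \cite{GS}), the numbers $g(\Lalg(\psi))$ and $\Lalg(\psi^g)$ agree up to a factor which is a unit above $p$. This gives (b).
\end{proof}

We also need the complex side. By the functional equation, $L(\chi,s)$ has a simple zero at $s=0$ for every non-trivial $\chi$ of type $(l,k)$. Hence all partial $L$-functions $L(\chi,s;\fc)$ with $\fc\in\Cl(\fg)$ and $\fg\neq\Ocal$ vanish at $s=0$. Write $L_\fg$ for the $L$-function without the Euler factors at $\fg$. Then
\begin{equation}\label{eq_complex}
L_\fg'(\chi,0)\neq0\quad\text{if $k+l>0$, or if $\fg\neq\Ocal$ is the conductor of $\chi$.}
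\end{equation}

\subsection{From characters to divisors}
Let $\varpi(m)$ denote the number of distinct prime factors of $m$.

\begin{prop}\label{prop_chars}
Let $\chi_0$ be a Hecke character of type $(l,k)$ and $\nu$ a character of order $m$, both defined modulo $\fg$. Assume $\Nm\fg>4$ and $L_\fg'(\chi_0\nu,0)\neq0$. Let $m_0\mid m$ and
\[
\mathcal J=\{j\in(\ZZ/m)^\times:j\equiv1\bmod m_0\},
\]
and assume that the $\chi_0\nu^j$ with $j\in\mathcal J$ are ramified. Let $\fq$ be a prime power dividing $\fg$, and let $m_\fq$ be the index of $\nu(\ker(\Cl(\fg)\to\Cl(\fq)))$ in $\mu_m$. Put
\[
r=m_02^{\varpi(m)}\frac{h(\fg)}m,\qquad r'=m_02^{\varpi(m_\fq)}\frac{h(\fq)}{m_\fq}.
\]
Then the embeddings $\iota$ for which no $L_\iota(\chi_0\nu^j)$ with $j\in\mathcal J$ is a unit have upper density at most
\[
C\,r\,r'\,(\Nm\fq)^{-1/r'}\log\Nm\fg,\qquad C=C(K,k,l).
\]
\end{prop}
\begin{proof}
We may assume $(\Nm\fq)^{1/r'}>\sqrt{d_K}$, since otherwise the bound is trivial.

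\emph{Step 1: a short relation.} For each prime $q\mid m$ choose $\xi_q\in\mu_m$ of order $q$. View the element
\[
w_0=\Bigl(\sum_{\xi\in\mu_{m_0}}\xi\,[\xi]\Bigr)\prod_{q\mid m}\bigl([1]-[\xi_q]\bigr)
\]
of the group ring as a function on $\mu_m$. In its Fourier expansion $w_0(\xi)=\sum_j\hat w_j\xi^j$ we have $\hat w_j\neq0$ exactly for $j\in\mathcal J$. For $\fc_0\in\Cl(\fg)$ put $w(\fc)=w_0(\nu(\fc\fc_0))$. Then
\begin{equation}\label{eq_arch}
\sum_\fc w(\fc)L'(\chi_0,0;\fc)=\sum_{j\in\mathcal J}\hat w_j\,\nu(\fc_0)^jL_\fg'(\chi_0\nu^j,0).
\end{equation}
The term $j=1$ is non-zero, so we can fix $\fc_0$ such that \eqref{eq_arch} is non-zero.

The support $\Sigma$ of $w$ has at most $r$ elements. Its image in $\Cl(\fq)$ has at most $r'$ elements. Indeed, $\nu$ induces a surjection from $\Cl(\fq)$ onto $\mu_m/\mu_{m/m_\fq}$, and $\xi_q$ is trivial in this quotient unless $q\mid m_\fq$.

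\emph{Step 2: the divisor.} Represent the image of $\Sigma$ in $\Cl(\fq)$ by integral ideals $\fa_1,\fa_2,\dots$ prime to $\fg$. Each $\fc\in\Sigma$ is the class of $y_\fc\fa_i$ for some $i=i(\fc)$ and some $y_\fc\in\Ocal$ with $y_\fc\equiv1\bmod\fq$. From now on congruences between elements of $K$ are understood locally at $\fg$.

The tuples $(\alpha_i)\in\bigoplus_i\fg\fa_i^{-1}$ with $\alpha_i\equiv\alpha_1\bmod\fg\fq$ form a sublattice. Its index is $\Nm\fq$ to the power of the number of summands minus one. By Minkowski's theorem it contains a non-zero tuple with
\[
|\alpha_i|^2\leq\sqrt{d_K}\,(\Nm\fq)^{1-1/r'}\,\Nm(\fg\fa_i^{-1})<\Nm(\fg\fq\fa_i^{-1}).
\]
If one $\alpha_i$ were zero, every $\alpha_j$ would lie in $\fg\fq\fa_j^{-1}$ and so be zero. Hence all $\alpha_i$ are non-zero.

Let $\varepsilon_0(y)=\chi_0((y))y^{-l}\bar y^{-k}$, a character of $(\Ocal/\fg)^\times$. Define
\[
\bb=\sum_{\fc\in\Sigma}w(\fc)\,\chi_0(\fa_i)\,\varepsilon_0(y_\fc)\,\alpha_i^l\bar\alpha_i^k\sum_{Q}[Q],
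\]
where $Q$ runs over $-\alpha_i^{-1}(y_\fc+\fg\fa_i^{-1})$ modulo $\Ocal$. Let $S$ be the set of all these $Q$. Let $Z$ be the set of $z\in\fq^{-1}/\Ocal$ for which $y(z):=1+\alpha_1z$ is prime to $\fg$. Then
\[
|S|\leq r\sqrt{d_K}\,(\Nm\fq)^{1-1/r'},\qquad|Z|\geq\Nm\fq/2.
\]
Both sets are killed by $N=\Nm\fg\cdot\prod_i[\fg\fa_i^{-1}:\alpha_i\Ocal]$, and $\log N\leq(r'+1)\log\Nm\fg$. The congruences satisfied by $\alpha_i$ and $y_\fc$ give
\begin{equation}\label{eq_translate}
y_\fc+\alpha_iz\equiv y_\fc\,y(z)\pmod\fg\qquad(z\in Z).
\end{equation}
In particular $Z\cap S=\emptyset$.

\emph{Step 3: the divisor is non-zero.} The group $\Ocal^\times$ injects into $(\Ocal/\fg)^\times$. So the integral ideals in the class of $y\fa_i$ are the $\beta\fa_i$ with $\beta\in y+\fg\fa_i^{-1}$, each occurring once. For $\operatorname{Re}s$ large this gives
\[
\sum_Qb_Q\sum_{\beta\in-Q+\Ocal}\frac{\beta^l\bar\beta^k}{|\beta|^{2s}}=\sum_{\fc\in\Sigma}w(\fc)\,\Nm(\alpha_i\fa_i)^s\,L(\chi_0,s;\fc).
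\]
Each $L(\chi_0,s;\fc)$ vanishes at $s=0$. So the derivative of the right-hand side at $s=0$ is \eqref{eq_arch}, which is non-zero. Hence $\bb\neq0$.

\emph{Step 4: degeneracy.} Let $p$ be large. We repeat the computation of Step 3 with the summand $\beta^{l+1-p}\bar\beta^k$, using \eqref{eq_series} and \eqref{eq_translate}. For $z\in Z$ we find
\[
\sum_Qb_Q\,e_{k,p-2-l}(z-Q;e_2^*)=\frac{\pm1}{\varepsilon_0(y(z))}\sum_{\fc\in\Sigma}w(\fc)\,\tau(\alpha_i\fa_i)\,\Lalg\bigl(\chi_0\tau^{-1};\fc\,y(z)\bigr).
\]
The same computation for a single class shows that each partial value is integral at $\iota$. Since $\tau(\alpha_i\fa_i)\equiv1$, the last sum is congruent to
\[
\sum_{j\in\mathcal J}\hat w_j\,\nu(\fc_0)^j\,\nu(y(z))^{-j}\,\Lalg_\fg(\chi_0\nu^j\tau^{-1}).
\]
If no $L_\iota(\chi_0\nu^j)$ is a unit, this is $\equiv0$ by Lemma \ref{lem_Katz}(a). So $\iota$ is degenerate for $(\bb,Z)$ with $\theta=1$ and $\lambda=0$. Theorem \ref{thm_main} and the bounds of Step 2 finish the proof.
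\end{proof}

\subsection{Proof of Theorem \ref{thmB}}\label{subsec_B}
Fix a character $\chi_0$ of type $(l,k)$, with $\chi_0=1$ if $k=l=0$. To $\chi$ we attach $\nu=\chi/\chi_0$ and the least common multiple $\fg$ of the conductors of $\chi$ and $\chi_0$. Then \eqref{eq_complex} applies. Let $m$ be the order of $\nu$.

Choose $m_1$ with $K(\chi_0)\cap\QQ^{\mathrm{ab}}\subset\QQ(\mu_{m_1})$, and put $m_0=\gcd(m,m_1)$. Then the characters $\chi_0\nu^j$ with $j\in\mathcal J$ are conjugate to $\chi$ over $K$. Suppose that $L_\iota(\chi)$ is a non-unit for every $\iota$ above $\fp$. By Lemma \ref{lem_Katz}(b), every such $\iota$ lies in the set bounded in Proposition \ref{prop_chars}. It remains to choose $\fq$ and to estimate $r$ and $r'$ for most pairs $(\fg,\nu)$.

There are $\gg Y^2$ characters $\chi$ with conductor of norm at most $Y$. They give $O(Y)$ ideals $\fg$, each with $O(Y)$ characters. Put $y=\log\log Y$ and fix $\varepsilon>0$. We claim that all but $O(\varepsilon Y^2)+o(Y^2)$ pairs satisfy the following conditions.
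\begin{enumerate}
\item $\varphi(\fg)$ has at most $y^3$ prime factors counted with multiplicity, and it is not divisible by $\ell^2$ for any prime $\ell>y^4$.
\item Every prime $\ell>y^4$ dividing $\varphi(\fg)$ divides $m$.
\item $\fg$ is exactly divisible by a prime $\fq$ of prime norm $q>Y^\varepsilon$.
\item For this $q$ we have $\varpi(q-1)\leq1.1y$, and the part of $q-1$ composed of primes $\leq y^4$ is at most $(\log Y)^{1/50}$.
\end{enumerate}

For a prime power $d$, let $s(d)$ be the sum of $1/\Nm\mathfrak r$ over the prime power ideals $\mathfrak r$ of norm $O(Y)$ with $d\mid\varphi(\mathfrak r)$. The Brun--Titchmarsh inequality gives $s(d)\ll y/d$. So the mean number of prime factors of $\varphi(\fg)$ is $\ll\sum_ds(d)\ll y^2$. The proportion of $\fg$ with $\ell^2\mid\varphi(\fg)$ is $\ll s(\ell)^2+s(\ell^2)\ll y^2/\ell^2$. This proves (a).

Given (a), condition (b) fails for a proportion at most $\sum1/\ell\leq y^3/y^4$ of the $\nu$. Here the sum is over the primes $\ell>y^4$ dividing $\varphi(\fg)$.

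The part of $\fg$ composed of primes of norm at most $Y^\varepsilon$ has mean logarithmic norm $O(\varepsilon\log Y)$. So all but a proportion $O(\varepsilon)+o(1)$ of the $\fg$ have a prime factor of larger norm. Such a factor is repeated or of degree two for only $o(Y)$ ideals $\fg$. This proves (c).

For (d) it suffices to show that $\sum1/q=o(1)$, where the sum is over the exceptional primes with $Y^\varepsilon<q\ll Y$. For the first condition this follows from Erd\H{o}s' theorem that $\varpi(q-1)$ has normal order $\log\log q$ \cite{Erd}. For the second, note that the sum of $1/q$ over the $q\equiv1\bmod d$ in this range is $O_\varepsilon(1/d)$ for prime powers $d\leq Y^{\varepsilon/2}$, by Brun--Titchmarsh. For larger $d$ it is $O(y/d)$. So the logarithm of the part of $q-1$ in question, summed with weights $1/q$, is $O_\varepsilon(\log y)=o(y)$. Markov's inequality gives (d).

Now assume (a)--(d) and let $Y$ be large. By (a) and (b), $h(\fg)/m$ has only prime factors $\leq y^4$, and $\log r\ll y^3\log y$. The kernel of $\Cl(\fg)\to\Cl(\fq)$ has order $\varphi(\fg\fq^{-1})$. By (a), this order is prime to every $\ell>y^4$ dividing $q-1$. By (b), all these $\ell$ divide $m_\fq$. With (d) we obtain
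\[
r'\ll2^{1.1y}(\log Y)^{1/50},\qquad\text{so that}\qquad r'\leq(\log Y)^{4/5}.
\]
The bound of Proposition \ref{prop_chars} is therefore at most $\exp(y^4-\varepsilon(\log Y)^{1/5})$. This is less than $\frac12\exp(-(\log Y)^{1/6})$ for large $Y$. Since $\varepsilon$ was arbitrary, the theorem follows.\qed

\subsection{Proof of Theorem \ref{thmC}}\label{subsec_C}
Let $\ell$ be the prime below $\fl$. Since $\Ocal_\fl=\ZZ_\ell$, the ray class group modulo $\fl^\infty$ is the product of $\ZZ_\ell$ and a finite group. So all $\nu\in\mathcal N$ take values in $\mu_{f\ell^\infty}$ for a fixed integer $f$. A character of conductor $\fl^i$ has order $m\gg\ell^i$.

Let $F_0$ be a Galois number field containing $K(\chi_0)$, and put $F_\infty=F_0(\mu_{f\ell^\infty})$. The number of primes of $F_\infty$ above $p$ is bounded by a constant times the index in $\ZZ_\ell^\times$ of the closed subgroup generated by $p$. By Dirichlet's theorem there is a $B$ such that this number is at most $B$ for all $\fp$ outside a set of upper density $\varepsilon/2$. Call the remaining $\fp$ \emph{good}.

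The group $\Gal(F_\infty/F_0)$ is open in $\varprojlim_i(\ZZ/f\ell^i)^\times$. The decomposition group of a prime above a good $\fp$ has index at most $B$ in it. So this decomposition group contains all elements congruent to $1$ modulo some $m_1$, where $m_1$ does not depend on $\fp$.

Let $\nu$ have conductor $\fq=\fl^i$ with $i$ large. Let $\fg$ be the conductor of $\chi_0\nu$ and put $m_0=\gcd(m,m_1)$. Then $\chi_0$ and $\nu$ are defined modulo $\fg$, \eqref{eq_complex} holds, and $r,r'$ are bounded independently of $\nu$. Suppose that $L_\iota(\chi_0\nu)$ is a non-unit for one $\iota$ above a large good $\fp$. The embeddings which induce the same prime of $F_\infty$ as $\iota$ form a proportion at least $1/B$ of those above $p$. By Lemma \ref{lem_Katz}(b), all of them lie in the set bounded in Proposition \ref{prop_chars}. Hence such $\fp$ have upper density at most $C'i\,\ell^{-i/C'}$, with $C'$ independent of $\nu$.

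By Lemma \ref{lem_Katz}(b) again, this set of primes depends, up to finitely many elements, only on the orbit of $\nu$ under $\Gal(\Qbar/F_0)$. The number of orbits of conductor $\fl^i$ is bounded independently of $i$. The series $\sum_ii\,\ell^{-i/C'}$ converges. So there is $i_0$ such that the bounds for all orbits with $i>i_0$ add up to at most $\varepsilon/2$. We take for $\mathcal N_\varepsilon$ the characters of conductor dividing $\fl^{i_0}$.\qed

\end{document}
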